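\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}

\newtheorem{subthm}{Theorem}[subsection]
\newtheorem{subprop}[subthm]{Proposition}
\newtheorem{sublem}[subthm]{Lemma}
\newtheorem{subcor}[subthm]{Corollary}

\theoremstyle{remark}
\newtheorem{subrem}[subthm]{Remark}
\newtheorem{subfacts}[subthm]{Facts}

\numberwithin{equation}{section}

\newcommand{\HH}{\mathrm{H}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\on}{\ \mathrm{on}\ }

\begin{document}

\title{Space curves and lifts modulo $p^2$}
\author{Claude}
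\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an algebraically closed field $k$ of characteristic $p>0$, with ring of Witt vectors $W$. We decide for which $p$ every smooth curve in $\PP^3_k$ lifts to projective $3$-space over $W/p^2W$. For each odd $p$ there is a smooth connected curve with no such lift, and hence with no lift over $W$. There are also a vector bundle on $\PP^3_k$ and an Artinian quotient of $k[x,y,z]$ which do not lift modulo $p^2$. For $p=2$, on the other hand, every closed subscheme of $\PP^3_k$ and every coherent sheaf on $\PP^3_k$ lifts modulo $4$.
\end{abstract}

\maketitle


\section{Introduction}
\label{s:intro}

The subject of this paper is the problem of lifting smooth curves in $\PP^3$ from characteristic $p$ to the Witt vectors. We solve this problem modulo $p^2$ for every prime $p$. The solution is of interest for two reasons. It shows that embedded curves can fail to lift already in $\PP^3$, the smallest projective space in which this could happen (see Question \ref{qu:curves}). It settles the same problem for algebras with three generators and for triples of commuting matrices (see Question \ref{qu:points}).

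Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $W$ is its ring of Witt vectors, and $W_2=W/p^2W$. A closed subscheme $Z$ of $\PP^n_k$ lifts over $W$ (resp. $W_2$) if it is the special fiber of a flat closed subscheme of $\PP^n_W$ (resp. $\PP^n_{W_2}$). Every smooth projective curve lifts over $W$ as an abstract scheme, and a plane curve lifts together with its embedding. A smooth curve in $\PP^3_k$ lifts if it is arithmetically Cohen--Macaulay, or if its normal bundle has no first cohomology. We refer to \cite[\S22]{hartshorne} for an account of lifting problems, and to \cite{eh} for questions about families of space curves. Vakil \cite{vakil} proved that there are smooth curves in $\PP^n_k$ which do not lift over $W_2$. His construction needs $n$ to be large, and it leaves the classical case open.

\begin{question}
\label{qu:curves}
Does every smooth curve in $\PP^3_k$ lift over $W$, or at least over $W_2$?
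\end{question}

There is a parallel problem in dimension zero. Artinian quotients of $k[x,y]$ always lift. Algebras with more generators which do not lift appear in \cite{hochster} and \cite[\S3]{bo}, and Jelisiejew \cite{jel} showed that the Hilbert scheme of points of $\Af^{16}$ has components lying entirely in characteristic $p$. Recently De Clercq \cite{declercq} found three commuting matrices over $\FF_3$, and four over $\FF_2$, which have no commuting lifts modulo $p^2$. This raises the following question.

\begin{question}
\label{qu:points}
For which $p$ does every Artinian quotient of $k[x,y,z]$ have a flat lift over $W_2$? For which $p$ does every triple of commuting matrices over $k$ lift to a commuting triple over $W_2$?
\end{question}

The next theorem answers both questions. More detailed statements are given in Theorem \ref{thm:main} and Corollaries \ref{cor:matrices} and \ref{cor:blowup}.

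\begin{thm}
\label{thm:bigmain}
The following are equivalent.
\begin{enumerate}
\item[i.] $p=2$.
\item[ii.] Every smooth connected curve in $\PP^3_k$ lifts over $W_2$.
\item[iii.] Every closed subscheme of $\PP^3_k$ lifts over $W_2$.
\item[iv.] Every vector bundle on $\PP^3_k$ lifts to $\PP^3_{W_2}$.
\item[v.] Every Artinian quotient of $k[x,y,z]$ lifts to a flat commutative $W_2$-algebra.
\item[vi.] Every triple of commuting matrices over $k$ lifts to a commuting triple over $W_2$.
\end{enumerate}
In particular, for every odd $p$ there is a smooth connected curve in $\PP^3_k$ which does not lift over $W$.
\end{thm}

The same division between $2$ and the odd primes has been found by Scavia \cite{scavia} in arithmetic. He proves that all mod $2$ Galois representations of a global field lift modulo $4$, and that for odd $p$ some mod $p$ representations do not lift modulo $p^2$. We do not use his results.

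Two limitations should be pointed out. Our examples come from an existence proof, and we do not know their degrees. Also, we exclude lifts only over those local rings in which $p$ is not in the square of the maximal ideal. We do not decide whether every space curve lifts over some ramified extension of $W$.

Two ideas in the proof have analogues in Bleher's work \cite{bleher} on deformation rings of modular representations. The first is that deformation problems can be moved from one module to another by operations which are invertible up to projective modules, such as the Heller operator (see \cite[\S\S2.1--2.2]{bleher}, and \cite{bc} for the Heller operator). It is then enough to study one convenient module. On $\PP^3$, sums of very negative line bundles play the part of the projective modules. Following Rao's construction of curves \cite{rao}, we use them to attach to any coherent sheaf a smooth curve which lifts over exactly the same Artinian rings. So we are free to look for a counterexample among the $k[x,y,z]$-modules $V$ of finite length.

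The second idea is to study $V$ by treating a mod $p$ deformation $\overline{U}$ of $V$ as a new object, and asking whether $\overline{U}$ lifts. In \cite[\S5.3]{bleher} a similar step determines the $2$-torsion in deformation rings such as $W[t]/(t^2,2t)$. Here we take $\overline{U}$ over $B=\FF_p[t]/(t^2)$. A lift of $V$ modulo $p^2$ gives a lift of $\overline{U}$ over $B'=(\ZZ/p^2)[t]/(t^2,pt)$. The class of $V$ in the Grothendieck group records only its length, but the class of $\overline{U}$ determines an element of $K_3(B)$. For odd $p$ we show that this element need not come from $K_3(B')$. The use of higher $K$-theory to produce modules of finite length is modeled on the work of Roberts and Srinivas \cite{rs}.

For $p=2$ the convenient objects are the vector bundles. We write the Frobenius pullback of the obstruction class of a bundle as a product of two extension classes. A Koszul complex and Serre duality then force the obstruction class to vanish.

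In \S\ref{s:prelim} we define lifts and pass from sheaves to bundles and curves (see Corollary \ref{cor:bundle} and Proposition \ref{prop:curve}). Odd primes are treated in \S\ref{s:odd} (see Proposition \ref{prop:odd}) and the prime $2$ in \S\ref{s:two} (see Proposition \ref{prop:two}). These results are combined in \S\ref{s:main}. What we need from the $K$-theory of schemes is collected in \S\ref{s:background}.


\section{Preliminaries: Lifts of sheaves and subschemes}
\label{s:prelim}

Let $\mathcal{C}$ be the category of commutative Artinian local $W$-algebras with residue field $k$. We write $P=\PP^3_k$, $\OO=\OO_P$, $\omega=\OO(-4)$, and $P_R=\PP^3_R$ for $R$ in $\mathcal{C}$. All sheaves are coherent.

\subsection{Lifts}
\label{ss:lifts}

A lift of a sheaf $M$ on $P$ over $R$ is an $R$-flat sheaf $M_R$ on $P_R$ together with an isomorphism $k\otimes_RM_R\cong M$. Lifts of vector bundles are vector bundles, and $M$ lifts if and only if $M(n)$ does. A lift of a closed subscheme $Z\subseteq P$ is an $R$-flat closed subscheme of $P_R$ with special fiber $Z$.

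\begin{subfacts}
\label{facts:flat}
Let $M_R$ and $N_R$ be lifts of $M$ and $N$ over $R$.
\begin{enumerate}
\item[i.] Let $u:M_R\to N_R$ have reduction $\overline{u}$. If $\overline{u}$ is injective, then $u$ is injective and $\mathrm{Coker}(u)$ is a lift of $\mathrm{Coker}(\overline{u})$. If $\overline{u}$ is surjective, then $u$ is surjective and $\mathrm{Ker}(u)$ is a lift of $\mathrm{Ker}(\overline{u})$.
\item[ii.] If $\Ext^{i+1}_P(M,N)=0$, then $\Ext^i_{P_R}(M_R,N_R)\to\Ext^i_P(M,N)$ is surjective.
\end{enumerate}
Part (i) follows from the local criterion for flatness and Nakayama's Lemma. For part (ii), flatness of $M_R$ gives $\Ext^j_{P_R}(M_R,N)=\Ext^j_P(M,N)$ for all $j$. Flatness of $N_R$ shows that the kernel of $N_R\to N$ has a finite filtration with quotients isomorphic to $N$. Now use the long exact sequence.
\end{subfacts}

\begin{subrem}
\label{rem:matrices}
Commuting matrices $X_1,X_2,X_3$ over $k$ define a $k[x,y,z]$-module, and so a sheaf on $P$ supported at finitely many points of $\Af^3_k$. This sheaf lifts over $R$ if and only if the $X_i$ have commuting lifts over $R$.

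Suppose the $X_i$ have entries in $\FF_p$. Choose arbitrary lifts $\tilde{X}_i$ over $\ZZ/p^2$ and write $[\tilde{X}_i,\tilde{X}_j]=pC_{ij}$. The matrices $\tilde{X}_i+pY_i$ commute if and only if
$$C_{ij}+[X_i,Y_j]+[Y_i,X_j]=0\qquad\mbox{for all $i,j$.}$$
This is a system of linear equations over $\FF_p$. Hence commuting lifts exist over $W_2$ if and only if they exist over $\ZZ/p^2$.
\end{subrem}

The next Lemma is proved by a standard determinant argument.

\begin{sublem}
\label{lem:ideal}
A closed subscheme $Z\subseteq P$ lifts over $R$ if and only if its ideal sheaf $I_Z$ lifts over $R$ as a sheaf.
\end{sublem}

\begin{proof}
If $Z$ lifts, then so does $I_Z$, by Facts \ref{facts:flat}(i). For the converse we may assume $Z\neq P$. Then $I_Z=f\cdot J(-d)$, where $f$ is a non-zero form of degree $d\ge 0$ and $J$ is the ideal sheaf of a subscheme $Y$ of codimension at least $2$. Let $J_R$ be a lift of $J$, and let $U=P\setminus Y$.

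Resolve $J_R$ by sums of line bundles on $P_R$. The third syzygy is $R$-flat and has locally free reduction, so it is locally free. Thus $J_R$ has a finite locally free resolution. Let $D$ be the determinant of this resolution. Since $J_R$ is invertible over $U$, we have $J_R|_U\cong D|_U$. The reduction of $D$ is trivial on $U$, and hence on $P$. As $\HH^1(P,\OO)=0$, Facts \ref{facts:flat} show that $D\cong\OO_{P_R}$.

The sheaf $\OO_{P_R}$ is filtered with quotients $\OO$, so its local cohomology sheaves along $Y$ vanish in degrees $0$ and $1$. Therefore the isomorphism $J_R|_U\cong\OO_{P_R}|_U$ extends to a homomorphism $u:J_R\to\OO_{P_R}$. Because $\HH^0(U,\OO)=k$, the reduction of $u$ is a non-zero scalar multiple of the inclusion $J\subseteq\OO$. Let $f_R$ be a form over $R$ lifting $f$. By Facts \ref{facts:flat}(i), the image of $f_R\,u:J_R(-d)\to\OO_{P_R}$ defines a lift of $Z$.
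\end{proof}

\subsection{Syzygies}
\label{ss:syzygies}

The following is our substitute for the invariance of deformation rings under the Heller operator.

\begin{sublem}
\label{lem:syzygy}
Let $0\to M'\to L\to M\to 0$ be an exact sequence of sheaves on $P$, where $L$ is a direct sum of copies of $\OO(-n)$. Suppose $\HH^1(P,M(n))=\HH^1(P,M(n-4))=0$. Then for each $R$ in $\mathcal{C}$, $M$ lifts over $R$ if and only if $M'$ does.
\end{sublem}

\begin{proof}
Let $L_R$ be the obvious lift of $L$. Suppose $M_R$ is a lift of $M$. Since $\Ext^1_P(L,M)=0$, the map $L\to M$ lifts to $L_R\to M_R$, and the kernel is a lift of $M'$.

Conversely, suppose $M'_R$ is a lift of $M'$. Consider the exact sequence
$$\Ext^1_P(L,L)\to\Ext^1_P(M',L)\to\Ext^2_P(M,L).$$
The first term is zero. By Serre duality the last term is dual to a sum of copies of $\HH^1(P,M(n-4))$, so it is zero as well. Hence $M'\to L$ lifts to $M'_R\to L_R$, and the cokernel is a lift of $M$.
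\end{proof}

\begin{subcor}
\label{cor:bundle}
For every sheaf $M$ on $P$ there is a vector bundle $E$ of rank at least $2$ such that $M$ and $E$ lift over the same rings in $\mathcal{C}$.
\end{subcor}

\begin{proof}
A sequence as in Lemma \ref{lem:syzygy} exists for all large $n$, and the rank of $L$ can be taken as large as we wish. Apply the Lemma three times. A third syzygy is locally free, since $P$ is regular of dimension $3$.
\end{proof}

\subsection{Smooth curves}
\label{ss:curves}

The next Lemma is a case of Kleiman's theorem on degeneracy loci \cite{kleiman}. We include the argument to make clear that it is valid in characteristic $p$.

\begin{sublem}
\label{lem:bertini}
Let $E$ be a vector bundle of rank $r\ge 2$ on $P$ such that $E(-1)$ is generated by global sections, and let $\det E=\OO(c)$. Then there is an exact sequence
\begin{equation}
\label{eq:bourbaki}
0\to\OO^{r-1}\to E\to I_C(c)\to 0
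\end{equation}
in which $C$ is non-empty and smooth of pure dimension $1$.
\end{sublem}

\begin{proof}
For each closed point $a$ of $P$, the hypothesis implies that $\HH^0(P,E)\to E/\mathfrak{m}_a^2E$ is surjective. So every $1$-jet at $a$ of an $r\times(r-1)$ matrix is realized by a map $\OO^{r-1}\to E$. The scheme $\Delta$ of matrices of non-maximal rank has codimension $2$, and it is smooth outside a subset of codimension $6$. The $1$-jets which meet the smooth part of $\Delta$ non-transversally have codimension $2+2=4$, because the $2\times 3$ matrices of rank less than $2$ have codimension $2$. Both $4$ and $6$ exceed $\dim P$. Hence the degeneracy scheme $C$ of a general map $\OO^{r-1}\to E$ is empty or smooth of pure dimension $1$. The Hilbert--Burch theorem gives (\ref{eq:bourbaki}). If $C$ were empty, (\ref{eq:bourbaki}) would split, and $\OO(-1)$ would be a quotient of the globally generated bundle $E(-1)$, which is impossible.
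\end{proof}

\begin{subprop}
\label{prop:curve}
For every sheaf $M$ on $P$ there is a smooth connected curve $C\subset P$ such that $M$ and $C$ lift over the same rings in $\mathcal{C}$.
\end{subprop}

\begin{proof}
Let $E_0$ be a bundle of rank $r\ge 2$ as in Corollary \ref{cor:bundle}. Put $E=E_0(n)$ and $c=c_1(E_0)+rn$. Since $n-c$ tends to $-\infty$ as $n$ grows, Serre vanishing and Serre duality allow us to choose $n$ such that $E(-1)$ is globally generated and
$$\HH^1(P,E)=\HH^1(P,E(-4))=\HH^1(P,E(-c))=0.$$
Let $C$ be as in Lemma \ref{lem:bertini}. By (\ref{eq:bourbaki}), $\HH^1(P,I_C(c+j))\cong\HH^1(P,E(j))$ for all $j$. The case $j=-c$ shows that $C$ is connected. The case $j=-4$ and Serre duality give
\begin{equation}
\label{eq:ext2}
\Ext^2_P(I_C(c),\OO)=0.
\end{equation}

If $E$ lifts over $R$, then so does the map $\OO^{r-1}\to E$, because $\HH^1(P,E)=0$. Its cokernel is a lift of $I_C(c)$. If $I_C(c)$ lifts over $R$, then by (\ref{eq:ext2}) and Facts \ref{facts:flat}(ii) the extension (\ref{eq:bourbaki}) lifts, and its middle term is a lift of $E$. The Proposition now follows from Lemma \ref{lem:ideal}.
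\end{proof}


\section{Odd characteristic}
\label{s:odd}

In this section $p$ is odd, and
$$B=\FF_p[t]/(t^2),\qquad B'=(\ZZ/p^2)[t]/(t^2,pt)\cong \ZZ/p^2\times_{\FF_p}B.$$
We will prove the following result.

\subsection{An algebra which does not lift}
\label{ss:oddstatement}

\begin{subprop}
\label{prop:odd}
There is an ideal $I$ of $\FF_p[x,y,z]$, containing a power of $(x,y,z)$, such that the matrices of $x$, $y$ and $z$ on $V=\FF_p[x,y,z]/I$ have no commuting lifts over $\ZZ/p^2$.
\end{subprop}

The proof is given in \S\ref{ss:oddproof}. It rests on two Lemmas, and on Proposition \ref{prop:rho}, whose proof is postponed to \S\ref{s:background}.

\subsection{A homomorphism on $K_3$ of the dual numbers}
\label{ss:k3}

The group $K_3(B)$ was computed by Evens and Friedlander \cite{ef}. We need only the following statement, which we prove directly.

\begin{sublem}
\label{lem:tau}
There is a non-zero homomorphism $\tau:K_3(B)\to\FF_p$ which vanishes on the images of $K_3(B')$ and of $K_3(\FF_p)$.
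\end{sublem}

\begin{proof}
Let $\g_n$ be the space of $n\times n$ matrices of trace zero over $\FF_p$. Let $\g=\bigcup_n\g_n$ and $\SL=\bigcup_n\SL_n$. Denote by $o\in\HH^2(\SL(\FF_p),\g)$ the class of the extension
$$1\to\g\to\SL(\ZZ/p^2)\to\SL(\FF_p)\to 1.$$
Each element of $\SL(B)$ is uniquely of the form $(1+tm)h$ with $m\in\g$ and $h\in\SL(\FF_p)$. The map $(1+tm)h\mapsto m$ is a $1$-cocycle. Let $\beta\in\HH^1(\SL(B),\g)$ be its class. Inflating $o$, and using the invariant pairing $(m,m')\mapsto\tr(mm')$, we obtain
$$\gamma=\tr(o\cup\beta)\in\HH^3(\SL(B),\FF_p).$$
The pullback of $\gamma$ to $\SL(\FF_p)$ is zero, since $\beta$ vanishes there. Its pullback to $\SL(B')$ is also zero, since $\SL(B')\to\SL(\FF_p)$ factors through $\SL(\ZZ/p^2)$, where $o$ vanishes.

We claim that $\gamma\neq 0$. Let $n=p+1$ and $H=\SL_n(\FF_p)$, and let $o_n\in\HH^2(H,\g_n)$ be the class of $\SL_n(\ZZ/p^2)$. We first recall why $o_n\neq 0$ (compare \cite[\S2]{kl}). Let $X$ be a nilpotent Jordan block of size $p+1$, so that $(1+X)^{p^2}=1$. Any lift $\tilde{X}$ of $X$ over $\ZZ/p^2$ satisfies $\tilde{X}^{p+1}\equiv 0 \bmod p$. Hence $p\tilde{X}^j=0$ for $j>p$, and $\tilde{X}^{p^2}=0$ because $p^2\ge 2(p+1)$. The coefficient $\binom{p^2}{j}$ is divisible by $p$ for $0<j<p^2$ and by $p^2$ for $0<j<p$, whereas $\binom{p^2}{p}$ is not divisible by $p^2$. It follows that
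$$(1+\tilde{X})^{p^2}=1+\binom{p^2}{p}\tilde{X}^p\neq 1.$$
So the extension does not split, and $o_n\neq 0$.

Now consider the spectral sequence of $\SL_n(B)=\g_n\rtimes H$,
$$E_2^{i,j}=\HH^i(H,\HH^j(\g_n,\FF_p))\Longrightarrow\HH^{i+j}(\SL_n(B),\FF_p).$$
Since $p$ does not divide $n$, the trace form identifies $\g_n$ with $\g_n^*=\HH^1(\g_n,\FF_p)$. The cocycle $\beta$ restricts to the identity map of $\g_n$. By multiplicativity of the spectral sequence, the restriction of $\gamma$ to $\SL_n(B)$ has filtration at least $2$ and is represented by $\pm o_n\in E_2^{2,1}$. The only differential which can reach this position is $d_2:E_2^{0,2}\to E_2^{2,1}$.

The automorphism $t\mapsto -t$ of $B$ acts on the spectral sequence, and it acts on $E_2^{2,1}$ as $-1$. In the universal coefficient sequence
$$0\to\g_n^*\to\HH^2(\g_n,\FF_p)\to(\Lambda^2\g_n)^*\to 0$$
it acts as $-1$ on the left term and as $+1$ on the right term. As $p$ is odd, $E_2^{0,2}$ is the sum of its two eigenspaces, and $d_2$ vanishes on the $(+1)$-eigenspace. The $(-1)$-eigenspace is $(\g_n^*)^H\cong\g_n^H$. This consists of the scalar matrices of trace zero, so it is zero. Hence $d_2=0$, which proves the claim.

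For a commutative local ring $A$ and $i\ge 2$ we have $K_i(A)=\pi_i(\mathrm{B}\SL(A)^+)$. So there is a natural Hurewicz map $K_3(A)\to\HH_3(\SL(A),\ZZ)$. Let $\tau$ be the Hurewicz map for $B$ followed by evaluation of $\gamma$. By naturality, $\tau$ vanishes on the images of $K_3(B')$ and $K_3(\FF_p)$. By \cite{vdk}, $K_2(B)\cong K_2(\FF_p)\oplus\Omega^1_{\FF_p/\ZZ}=0$. Thus $\mathrm{B}\SL(B)^+$ is $2$-connected, and the Hurewicz theorem gives $\HH^3(\SL(B),\FF_p)\cong\Hom(K_3(B),\FF_p)$. Since $\gamma\neq 0$, we conclude that $\tau\neq 0$.
\end{proof}

\subsection{Modules of finite length}
\label{ss:finitelength}

For a commutative Noetherian ring $A$, let $G(A)$ be the Grothendieck group of those perfect complexes of $A[x,y,z]$-modules whose cohomology is annihilated by a power of $(x,y,z)$. Derived base change makes $G$ a functor of $A$.

Suppose $M$ is an $A[x,y,z]$-module which is free of finite rank over $A$, and on which $x$, $y$ and $z$ act nilpotently. The Koszul complex of the three operators $x\otimes 1-1\otimes x$, $y\otimes 1-1\otimes y$, $z\otimes 1-1\otimes z$ on $A[x,y,z]\otimes_AM$ is a finite free resolution of $M$. So $M$ has a class $[M]\in G(A)$, and a ring homomorphism $A\to A_1$ sends $[M]$ to $[A_1\otimes_AM]$.

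The two reductions in the next proof are known for Cohen--Macaulay local rings in general (see \cite{rs} for the first and \cite{smoke} for the second).

\begin{sublem}
\label{lem:cyclic}
The group $G(B)$ is generated by the classes of the cyclic $B[x,y,z]$-modules which are free of finite rank over $B$ and on which $x$, $y$ and $z$ act nilpotently.
\end{sublem}

\begin{proof}
Let $S=B[x,y,z]$ and $J_N=(x^N,y^N,z^N)$. Let $G'\subseteq G(B)$ be the subgroup generated by the classes in the statement. It contains $[S/J_N]$ for all $N\ge 1$.

Let $Q$ be a perfect complex as in the definition of $G(B)$. The module $S/J_N$ is resolved by the Koszul complex of $x^N,y^N,z^N$. The direct limit of the duals of these complexes is the extended \v{C}ech complex of $x,y,z$. Since $Q$ becomes acyclic when any one of $x,y,z$ is inverted, evaluation at $1$ gives isomorphisms
\begin{equation}
\label{eq:limit}
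\varinjlim_N\,\Hom_{D(S)}(S/J_N,Q[i])\cong\HH^i(Q).
\end{equation}
Suppose the cohomology of $Q$ lies in degrees $a,\ldots,b$ with $a<b$. By (\ref{eq:limit}) there is a morphism $(S/J_N)^s[-b]\to Q$ which is surjective on $\HH^b$. Its cone has cohomology in degrees $a,\ldots,b-1$, and has the same class as $Q$ modulo $G'$. By induction, $[Q]$ is congruent modulo $G'$ to $\pm[M]$, where $M$ is an $S$-module of finite length and finite projective dimension, annihilated by some $J_N$. Since $S$ is free over $B$, $M$ has finite projective dimension over the Artinian local ring $B$. Hence $M$ is free over $B$.

We show by induction on the number of generators that $[M]\in G'$ for every such $M$. Suppose $M$ is generated by $m_1,\ldots,m_s$ with $s\ge 2$, and $J_NM=0$. The module $J_N/J_N^2$ is free over $S/J_N$ on $x^N,y^N,z^N$. So there is a homomorphism $J_N\to M$ sending these three elements to $m_1,m_2,0$. Pushing out $0\to J_N\to S\to S/J_N\to 0$ along it, we obtain an exact sequence
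$$0\to M\to M_1\to S/J_N\to 0.$$
The image $e$ of $1\in S$ in $M_1$ satisfies $x^Ne=m_1$ and $y^Ne=m_2$. Thus $M_1$ is generated by the $s-1$ elements $e,m_3,\ldots,m_s$. It is again free of finite rank over $B$, with $x,y,z$ acting nilpotently. Therefore $[M]=[M_1]-[S/J_N]$ lies in $G'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:odd}}
\label{ss:oddproof}

Let $\rho_A:G(A)\to K_3(A)$ be the natural homomorphism of Proposition \ref{prop:rho}, let $\tau$ be as in Lemma \ref{lem:tau}, and define
$$\theta=\tau\circ\rho_B:G(B)\to\FF_p.$$
By naturality of $\rho$, the map $\theta$ vanishes on the image of $G(B')$.

We check that $\theta\neq 0$. Choose $\xi\in K_3(B)$ with $\tau(\xi)\neq 0$. Let $\xi_0$ be the image of $\xi$ under $B\to\FF_p\to B$, so that $\tau(\xi_0)=0$. Let $\Xi\in K_3(B[u,v,w])$ be the image of $\xi$ under the ring homomorphism $t\mapsto uvwt$. The value of $\Xi$ at $(u,v,w)=(1,1,1)$ is $\xi$, and its value at each of the other seven points of $\{0,1\}^3$ is $\xi_0$. By Proposition \ref{prop:rho}, $\xi-\xi_0$ lies in the image of $\rho_B$. Hence $\theta\neq 0$.

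By Lemma \ref{lem:cyclic} there is a cyclic $B[x,y,z]$-module $\overline{U}$, free of finite rank over $B$ and with $x,y,z$ acting nilpotently, such that $\theta([\overline{U}])\neq 0$. Put $V=\overline{U}/t\overline{U}$. Then $V\cong\FF_p[x,y,z]/I$ for an ideal $I$ containing a power of $(x,y,z)$.

Fix a $B$-basis of $\overline{U}$, and suppose that the resulting matrices of $x,y,z$ on $V$ have commuting lifts over $\ZZ/p^2$. These lifts agree over $\FF_p$ with the matrices of $x,y,z$ on $\overline{U}$. Together they therefore define three commuting matrices over the fiber product $B'$. These matrices are nilpotent, because they are nilpotent modulo the nilpotent maximal ideal of $B'$. We obtain a $B'[x,y,z]$-module $U'$, free of finite rank over $B'$, with $B\otimes_{B'}U'\cong\overline{U}$. Then $[\overline{U}]$ is the image of $[U']\in G(B')$, so $\theta([\overline{U}])=0$. This contradiction proves Proposition \ref{prop:odd}. \qed


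\section{Characteristic two}
\label{s:two}

In this section $p=2$, and $F:P\to P$ is the absolute Frobenius morphism. All signs can be ignored.

\subsection{Obstruction classes}
\label{ss:obstruction}

\begin{subprop}
\label{prop:two}
Every vector bundle on $P$ lifts over $W_2$.
\end{subprop}

The proof uses two Lemmas. Let $E$ be a vector bundle on $P$. Choose bases of $E$ on the members of an affine open cover, with transition matrices $g_{ij}$ satisfying $g_{ij}g_{jl}=g_{il}$. Choose lifts $\tilde{g}_{ij}$ of these matrices to $P_{W_2}$, and write
\begin{equation}
\label{eq:cocycle}
\tilde{g}_{ij}\tilde{g}_{jl}-\tilde{g}_{il}=2\,o_{ijl}.
\end{equation}
We read $o_{ijl}$ as an endomorphism of $E$, using the $l$-th basis on the source and the $i$-th basis on the target. These endomorphisms form a \v{C}ech cocycle. Its class $o(E)\in\Ext^2_P(E,E)$ is independent of the choices, and it vanishes if and only if $E$ lifts over $W_2$ (see \cite[\S7]{hartshorne}).

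The morphism $F$ lifts to an endomorphism of $P_{W_2}$, which acts on $W_2$ by its Frobenius automorphism and squares the homogeneous coordinates. Applying this endomorphism to (\ref{eq:cocycle}) gives
\begin{equation}
\label{eq:frob}
F^*o(E)=o(F^*E).
\end{equation}

Let $S^2E$ be the symmetric square of $E$, and let $\Gamma^2E\subseteq E\otimes E$ be the bundle of symmetric tensors. There are natural exact sequences
\begin{gather}
0\to F^*E\xrightarrow{\;\iota_E\;}S^2E\to\Lambda^2E\to 0,\label{eq:sym}\\
0\to\Lambda^2E\to\Gamma^2E\to F^*E\to 0.\label{eq:div}
\end{gather}
In (\ref{eq:sym}) the maps are $F^*e\mapsto e^2$ and $ee'\mapsto e\wedge e'$. In (\ref{eq:div}) they are $e\wedge e'\mapsto e\otimes e'+e'\otimes e$ and $e\otimes e\mapsto F^*e$. Denote the classes of these sequences by
$$a_E\in\Ext^1_P(\Lambda^2E,F^*E),\qquad b_E\in\Ext^1_P(F^*E,\Lambda^2E).$$
The connection between these sequences and lifting modulo $p^2$ is known (see e.g. \cite{petrov}). In our case it is a short calculation.

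\begin{sublem}
\label{lem:product}
We have $o(F^*E)=a_E\circ b_E$.
\end{sublem}

\begin{proof}
A basis $(e_r)$ of $E$ gives the basis $e_r^2$, $e_ue_v$ ($u<v$) of $S^2E$, and the basis $e_r\otimes e_r$, $e_u\otimes e_v+e_v\otimes e_u$ ($u<v$) of $\Gamma^2E$. In these bases a matrix $g$ acts by block triangular matrices, whose off-diagonal blocks are, respectively,
$$\mathsf{A}(g)_{r,(u,v)}=g_{ru}g_{rv},\qquad \mathsf{B}(g)_{(u,v),s}=g_{us}g_{vs}.$$
So $a_E$ and $b_E$ are represented by the cocycles $\mathsf{A}(g_{ij})$ and $\mathsf{B}(g_{ij})$, and $a_E\circ b_E$ is represented by $\mathsf{A}(g_{ij})\mathsf{B}(g_{jl})$.

For a matrix $g$ of functions on an affine open subset of $P$, let $g^{[2]}$ be obtained by lifting each entry to $P_{W_2}$ and squaring it. This does not depend on the lifts. The matrices $g_{ij}^{[2]}$ lift the transition matrices of $F^*E$. Expanding the square of $\sum_u\tilde{g}_{ru}\tilde{h}_{us}$ shows that
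$$(gh)^{[2]}=g^{[2]}h^{[2]}+2\,\mathsf{A}(g)\mathsf{B}(h).$$
Comparison with (\ref{eq:cocycle}) proves the Lemma.
\end{proof}

\begin{sublem}
\label{lem:koszul}
Let $E$ and $E'$ be vector bundles on $P$, and let $\beta\in\Ext^1_P(E,E')$. Then
$$b_{E'}\circ F^*\beta\circ a_E=0\qquad\mbox{in }\Ext^3_P(\Lambda^2E,\Lambda^2E').$$
\end{sublem}

\begin{proof}
Represent $\beta$ by an extension $0\to E'\to U\to E\to 0$, and consider the diagram
$$\begin{array}{ccccccccccc}
0&\to&\Lambda^2E'&\to&\Gamma^2E'&\to&F^*U&\to&F^*E&\to&0\\[.5ex]
&&\|&&\downarrow&&\phantom{\scriptstyle\iota_U}\downarrow{\scriptstyle\iota_U}&&\phantom{\scriptstyle\iota_E}\downarrow{\scriptstyle\iota_E}&&\\[.5ex]
0&\to&\Lambda^2E'&\to&E'\otimes U&\to&S^2U&\to&S^2E&\to&0.
\end{array}$$
The top row is the splice of (\ref{eq:div}) for $E'$ with the Frobenius pullback of the given extension. It represents $b_{E'}\circ F^*\beta$. The bottom row is the Koszul complex, whose first map is $e\wedge e'\mapsto e\otimes e'+e'\otimes e$ and whose second map is multiplication. One sees that it is exact by writing $U=E'\oplus E$ locally. The second vertical map is the inclusion $\Gamma^2E'\subseteq E'\otimes E'\subseteq E'\otimes U$.

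The outer squares clearly commute. The middle square commutes because both composites send $e\otimes e$ to $e^2$, and such elements generate $\Gamma^2E'$ locally. So if $\kappa$ is the class of the bottom row, then $b_{E'}\circ F^*\beta=\kappa\circ\iota_E$. Finally, $\iota_E\circ a_E=0$, because the pushout of (\ref{eq:sym}) along its own first map splits.
\end{proof}

\subsection{Proof of Proposition \ref{prop:two}}

By Serre duality, composition followed by the trace is a perfect pairing
$$\Ext^2_P(E,E)\times\Ext^1_P(E,E\otimes\omega)\to\HH^3(P,\omega).$$
So we must show that $\tr((o(E)\otimes 1)\circ\beta)=0$ for all $\beta\in\Ext^1_P(E,E')$, where $E'=E\otimes\omega$. The sequences (\ref{eq:sym}) and (\ref{eq:div}) for $E'$ are obtained from those for $E$ by tensoring with $\omega^2=F^*\omega$. We apply in turn (\ref{eq:frob}) together with Lemma \ref{lem:product}, the cyclic invariance of the trace, and Lemma \ref{lem:koszul}. This gives
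$$F^*\tr((o(E)\otimes 1)\circ\beta)=\tr(a_{E'}\circ b_{E'}\circ F^*\beta)=\tr(b_{E'}\circ F^*\beta\circ a_E)=0$$
in $\HH^3(P,\omega^2)$. The map $F^*:\HH^3(P,\omega)\to\HH^3(P,\omega^2)$ sends the \v{C}ech class $\lambda/(x_0x_1x_2x_3)$ to $\lambda^2/(x_0x_1x_2x_3)^2$, so it is injective. Hence $o(E)=0$. \qed


\section{Lifts modulo $p^2$}
\label{s:main}

We now return to arbitrary $p$. In \S\ref{ss:mainthm} we state the main result and two consequences. The proofs are in \S\ref{ss:proofs}.

\subsection{The Main Theorem}
\label{ss:mainthm}

\begin{subthm}
\label{thm:main}
\hspace{1em}
\begin{enumerate}
\item[i.] Suppose $p$ is odd. There are a finite subscheme $Z\subset\Af^3_k\subset P$, defined over $\FF_p$ and supported at the origin, a vector bundle $E$ on $P$, and a smooth connected curve $C\subset P$ with the following property. If $R$ is a Noetherian local $W$-algebra with residue field $k$ and $p\not\in\mathfrak{m}_R^2$, then none of $Z$, $\OO_Z$, $E$ and $C$ has a flat lift to $\PP^3_R$.
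\item[ii.] Suppose $p=2$. Then every coherent sheaf on $P$ and every closed subscheme of $P$ lifts over $W_2$.
\end{enumerate}
\end{subthm}

Together with known results, this determines when representations of free abelian groups lift modulo $p^2$.

\begin{subcor}
\label{cor:matrices}
Let $d\ge 1$. All homomorphisms $\ZZ^d\to\GL_n(\FF_p)$, for all $n$, lift to $\GL_n(\ZZ/p^2)$ if and only if $d\le 2$ or $(d,p)=(3,2)$.
\end{subcor}

Achinger and Zdanowicz \cite{az} obtained rational threefolds which do not lift by blowing up many points and lines in $\PP^3$. Modulo $p^2$, one blow-up is enough when $p$ is odd.

\begin{subcor}
\label{cor:blowup}
For odd $p$ there is a smooth projective rational threefold over $k$ of Picard number $2$ which has no flat lift over $W_2$.
\end{subcor}

\begin{subrem}
\label{rem:degree}
The degree of $C$ in Theorem \ref{thm:main}(i) must tend to infinity with $p$. Indeed, smooth space curves of bounded degree are parametrized by a scheme of finite type over $\ZZ$. After a suitable integer is inverted, this scheme is a finite union of locally closed subschemes which are smooth over $\ZZ$. Every $k$-point of such a subscheme lifts to a $W$-point.
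\end{subrem}

\subsection{Proofs}
\label{ss:proofs}

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
Let $p$ be odd, and let $Z$ be defined by the ideal $I$ of Proposition \ref{prop:odd}. By Remark \ref{rem:matrices}, the sheaf $\OO_Z$ does not lift over $W_2$, and so neither does $Z$. Corollary \ref{cor:bundle} and Proposition \ref{prop:curve}, applied to $\OO_Z$, give a bundle $E$ and a smooth connected curve $C$ which do not lift over $W_2$.

Now let $R$ be as in part (i). Choose a complement to the line spanned by $p$ in $\mathfrak{m}_R/\mathfrak{m}_R^2$, and let $\mathfrak{a}$ be its preimage in $\mathfrak{m}_R$. Then $R/\mathfrak{a}$ has length $2$ and its maximal ideal is generated by $p$. So $R/\mathfrak{a}\cong W_2$ as a $W$-algebra, and a lift over $R$ would give a lift over $W_2$. This proves part (i).

Let $p=2$. By Proposition \ref{prop:two} and Corollary \ref{cor:bundle}, every coherent sheaf on $P$ lifts over $W_2$. By Lemma \ref{lem:ideal}, so does every closed subscheme.
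\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:bigmain}$]
If $p=2$, then (ii)--(vi) follow from Theorem \ref{thm:main}(ii) and Remark \ref{rem:matrices}. If $p$ is odd, then (ii), (iii), (iv) and (vi) fail by Theorem \ref{thm:main}(i) and the same Remark. Suppose the coordinate ring of $Z$ had a flat commutative lift over $W_2$. Multiplication by lifts of $x$, $y$ and $z$ would make it a lift of the sheaf $\OO_Z$. Hence (v) fails as well.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:matrices}$]
The case $d=1$ is clear. By \cite{cdf}, every representation over $\FF_p$ of the fundamental group of a closed orientable surface lifts to $\ZZ/p^2$, and genus one gives the case $d=2$. The case $(d,p)=(3,2)$ follows from Theorem \ref{thm:main}(ii) and Remark \ref{rem:matrices}. For $p=2$ and $d\ge 4$, representations which do not lift are constructed in \cite{declercq}. For $p$ odd and $d\ge 3$, let the first three generators act as $1+x$, $1+y$ and $1+z$ on the module $V$ of Proposition \ref{prop:odd}, and let the others act trivially.
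\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:blowup}$]
Blow up $P$ along the curve $C$ of Theorem \ref{thm:main}(i). If the blow-up of a smooth variety along a smooth center of codimension at least $2$ lifts over a ring in $\mathcal{C}$, then the variety lifts together with the embedded center (see \cite[\S2]{ls} and \cite[\S2]{az}). The only lift of $P$ over $W_2$ is $P_{W_2}$, because the tangent bundle of $P$ has no first cohomology. So a lift of the blow-up would give a lift of $C$.
\end{proof}


\section{Background: $K$-theory with supports}
\label{s:background}

For a Noetherian scheme $X$ and a closed subset $T$, let $K_n(X\on T)$ be the $n$-th $K$-group of the perfect complexes on $X$ which are acyclic outside $T$, as defined by Thomason and Trobaugh \cite{tt}. For $n=0$ this is the Grothendieck group of such complexes.

\subsection{Three theorems of Thomason and Trobaugh}

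\begin{subfacts}
\label{facts:tt}
The following statements are \cite[Thms. 7.1, 7.3 and 7.4]{tt}. All maps in them are compatible with pullback.
\begin{enumerate}
\item[i.] If $U\subseteq X$ is open and contains $T$, then $K_n(X\on T)\cong K_n(U\on T)$.
\item[ii.] Pullback followed by multiplication by $[\OO]$ and by $[\OO(-1)]$ gives an isomorphism $K_n(X\on T)^2\cong K_n(\PP^1_X\on\PP^1_T)$.
\item[iii.] If $Y\subseteq X$ is closed with complement $U$, there is a long exact sequence
\begin{multline*}
\cdots\to K_n(X\on T)\to K_n(U\on U\cap T)\\
\to K_{n-1}(X\on Y\cap T)\to K_{n-1}(X\on T)\to\cdots.
\end{multline*}
\end{enumerate}
\end{subfacts}

\subsection{From $K_0$ to $K_3$}

The next result is an iterated form of the classical relation between $K$-groups of polynomial rings and $K$-groups of nilpotent endomorphisms. Recall the group $G(A)$ from \S\ref{ss:finitelength}.

\begin{subprop}
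\label{prop:rho}
For commutative Noetherian rings $A$ there is a homomorphism $\rho_A:G(A)\to K_3(A)$, natural in $A$, whose image contains
\begin{equation}
\label{eq:alternating}
\sum_{(a,b,c)\in\{0,1\}^3}(-1)^{3-a-b-c}\;\Xi(a,b,c)
\end{equation}
for every $\Xi\in K_3(A[u,v,w])$. Here $\Xi(a,b,c)$ is the image of $\Xi$ under evaluation at $(u,v,w)=(a,b,c)$.
\end{subprop}

\begin{proof}
Let $G^j_n(A)=K_n(\Af^j_A\on 0)$, where $0$ denotes the zero section. Thus $G^0_3=K_3$ and $G^3_0=G$. For a functor $\Phi$ from rings to abelian groups, let $N\Phi(A)$ be the cokernel of the split injection $\Phi(A)\to\Phi(A[u])$. We first construct natural surjections
\begin{equation}
\label{eq:nil}
G^{j+1}_{n-1}\to NG^j_n\qquad(j\ge 0,\ n\ge 1).
\end{equation}

Let $X=\PP^1\times\Af^j_A$, with coordinate $x$ on $\PP^1$. Let $T=\PP^1\times 0$, and let $Y$ be the divisor $x=0$. The complement $U$ of $Y$ is $\Af^j_{A[u]}$, where $u=1/x$. So $K_n(U\on U\cap T)=G^j_n(A[u])$. By Facts \ref{facts:tt}(i), $K_n(X\on Y\cap T)=G^{j+1}_n(A)$. Since $[\OO_Y]=[\OO_X]-[\OO_X(-1)]$, Facts \ref{facts:tt}(ii) give
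$$K_n(X\on T)=G^j_n(A)\cdot[\OO_X]\;\oplus\;G^j_n(A)\cdot[\OO_Y].$$
Restriction to $U$ is the injection $G^j_n(A)\to G^j_n(A[u])$ on the first summand, and it is zero on the second. Hence Facts \ref{facts:tt}(iii) yield a natural exact sequence
$$0\to NG^j_n(A)\to G^{j+1}_{n-1}(A)\to G^j_{n-1}(A)\cdot[\OO_Y]\to 0.$$
This sequence is split, naturally in $A$, by pullback followed by multiplication by the class of $\OO_Y$ in $K_0(X\on Y)$. The resulting projection onto the left term is (\ref{eq:nil}).

The operation $N$ takes natural surjections to natural surjections. We therefore obtain natural surjections
$$G=G^3_0\to NG^2_1\to N^2G^1_2\to N^3K_3.$$
The group $N^3K_3(A)$ is the quotient of $K_3(A[u,v,w])$ by the images of $K_3(A[u,v])$, $K_3(A[u,w])$ and $K_3(A[v,w])$. The alternating sum (\ref{eq:alternating}) vanishes on these three images, so it defines a natural homomorphism $N^3K_3(A)\to K_3(A)$. Its composite with the surjection $G(A)\to N^3K_3(A)$ is the required map $\rho_A$.
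\end{proof}


\end{document}
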